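\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\re}{\mathbb R}
\newcommand{\I}{\mathbb I}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}
\title{Holonomy rigidity of Anosov optical hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dairbekov and Paternain proved that a 1-form on a closed $n$-manifold is exact if it integrates to zero over the closed characteristics of an Anosov optical hypersurface. We prove the non-abelian version for $n\ge3$: a unitary connection of any rank with trivial holonomy along the closed characteristics is trivial. For $n=3,4$ we assume that the twisting form $\Omega$ has $\Omega^{n-2}$ exact. More generally, a connection whose curvature lies below an explicit threshold is determined, among all unitary connections, by the traces of these holonomies. The threshold is optimal in every dimension. The examples showing this also disprove a conjecture of Ceki\'c and Lefeuvre.
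\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a closed connected manifold of dimension $n\geq 2$, and all objects are smooth. A closed 2-form $\Omega$ on $M$ turns the cotangent bundle $\tau:T^*M\to M$ into a symplectic manifold with form $-d\lambda+\tau^*\Omega$, where $\lambda$ is the Liouville form. A closed connected hypersurface $\Sigma\subset T^*M$ is {\it optical} if it cuts every fibre in a hypersurface with positive definite second fundamental form. It is {\it Anosov} if its oriented characteristics are the orbits of an Anosov flow.

The main theorem of Dairbekov and Paternain \cite{DP} says that, for such a $\Sigma$, a 1-form $\theta$ on $M$ is exact as soon as $\tau^*\theta$ has zero integral over each closed characteristic. This is a statement about the holonomy of the connections $d+is\theta$, $s\in\re$, on the trivial line bundle. We extend it to Hermitian vector bundles of arbitrary rank. Two unitary connections are called {\it gauge equivalent} if there is a parallel unitary isomorphism between their bundles.

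\medskip

\noindent{\bf Theorem A.} {\it Let $n\ge3$ and let $\Sigma\subset (T^*M,-d\lambda+\tau^*\Omega)$ be an Anosov optical hypersurface. If $n=3$ or $4$, assume that $\Omega^{n-2}$ is exact. A unitary connection over $M$ is gauge equivalent to the trivial one if and only if its holonomy along $\tau(\Gamma)$ is the identity for every closed characteristic $\Gamma$.

More generally, a unitary connection is gauge equivalent to a given flat unitary connection if and only if their holonomies along $\tau(\Gamma)$ have the same trace for every primitive closed characteristic $\Gamma$.}

\medskip

For $n\ge5$ the form $\Omega^{n-2}$ is zero, so there is no condition on $\Omega$. Connections with trivial holonomy along all closed orbits are called {\it transparent}. Negatively curved surfaces carry many non-trivial ones \cite{Pa1}, so the restriction $n\ge3$ is necessary.

We derive Theorem A from a result on magnetic flows. Let $F$ be a Finsler metric on $M$, not necessarily reversible, with unit sphere bundle $\pi:SM\to M$. Let $\phi$ be the magnetic flow of $(F,\Omega)$ on $SM$ and $X$ its generator. Transversally to the orbits, the linearization of $\phi$ is a Jacobi equation $\ddot z+\RR z=0$ (Subsection \ref{frame}). Let $\kappa$ be the largest number such that
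\begin{equation}\label{kappa}
\int_\re\{|\dot z|^2-\langle \RR z,z\rangle\}\,dt\ \ge\ \kappa\int_\re|z|^2\,dt
\end{equation}
for every compactly supported field $z$ along every orbit. If $\phi$ is Anosov, then $\kappa>0$ (Lemma \ref{index}). For a Riemannian geodesic flow with sectional curvature $K\le-1$ we have $\kappa\ge1$.

For a 2-form $\F$ on $M$ with values in skew-Hermitian endomorphisms, put
\[
\|\F\|_\infty^2:=\max_{(x,v)\in SM}\ \frac1{n-1}\Big\|\sum_{i=1}^{n-1}\F(v,e_i)^*\F(v,e_i)\Big\|_{\rm op}.
\]
Here $(e_i)$ is a basis of $T_v(S_xM)\subset T_xM$ which is orthonormal for the fundamental tensor of $F$. In the Riemannian case $\|\F\|_\infty$ is at most the maximum of $\|\F(v,w)\|_{\rm op}$ over orthonormal pairs $v,w$. A {\it Higgs field} is a skew-Hermitian endomorphism $\Phi$ of the bundle. The holonomy of a pair $(\nabla,\Phi)$ along a unit speed curve $\gamma$ is defined by the equation $\nabla_{\dot\gamma}s+\Phi s=0$.

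\medskip

\noindent{\bf Theorem B.} {\it Suppose that $n\ge3$, that the magnetic flow of $(F,\Omega)$ is Anosov, and that $\Omega^{n-2}$ is exact. Let $(E_1,\nabla_1)$ be a Hermitian bundle with a unitary connection whose curvature $\F_1$ satisfies
\[
\|\F_1-i\beta\Id\|_\infty<\kappa/2
\]
for some real $2$-form $\beta$. Let $(E_2,\nabla_2)$ be any Hermitian bundle with any unitary connection, and let $\Phi$ be any Higgs field on $E_2$.

If the holonomies of $\nabla_1$ and $(\nabla_2,\Phi)$ have the same trace along every primitive closed magnetic geodesic, then $\Phi=0$ and $\nabla_2$ is gauge equivalent to $\nabla_1$.}

\medskip

The main point is that nothing is assumed about $(E_2,\nabla_2,\Phi)$. We prove a form of the theorem for all $n\ge2$ and all $\Omega$ (Theorem \ref{general}), and this form contains Theorems A and B of \cite{DP} in full. The closest earlier results are the following.

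\begin{enumerate}
\item The scalar case is \cite{DP}. Line bundles over Anosov Riemannian manifolds are treated by Paternain \cite{Pa1}. For scalar extensions to tensors of higher order, under curvature conditions, see Beaufort \cite{Be}.
\item Guillarmou, Paternain, Salo and Uhlmann \cite{GPSU} show that transparent pairs over negatively curved manifolds are trivial if they admit no twisted conformal Killing tensors. This holds when the curvature of the unknown connection is small. See also \cite{Sh} for manifolds with boundary.
\item For Anosov Riemannian manifolds, Ceki\'c and Lefeuvre \cite{CL1} prove that holonomy traces determine a connection locally near a generic one. They obtain global injectivity within the class of flat connections and within sums of line bundles. In negative curvature they also obtain it under a spectral condition, which holds when both connections have small curvature.
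\item In \cite{CL2} the same authors prove global injectivity in negative curvature for bundles whose rank is small compared with $n$.
\end{enumerate}

Each of these results restricts the unknown connection. As far as we know, Theorem A is new even for the geodesic flow of a hyperbolic manifold.

Two cases remain open in rank at least two: $n=3$ with $[\Omega]\ne0$, and $n=4$ with $[\Omega]^2\ne0$. There we show that the only possible obstruction is a homotopy invariant $\Q$. We do not know whether it can be non-zero under the other hypotheses of Theorem B.

\subsection{Negative curvature and spectral rigidity}
For geodesic flows in negative curvature the threshold is explicit, and only hyperbolic metrics can be extremal.

\medskip

\noindent{\bf Corollary 1.} {\it Let $(M,g)$ be Riemannian with $n\ge3$ and $K\le-1$, and let $\Omega=0$. The conclusion of Theorem B holds whenever $\|\F_1\|_\infty<1/2$. Unless $K\equiv-1$, it also holds when $\|\F_1\|_\infty=1/2$.}

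\medskip

\noindent{\bf Corollary 2.} {\it Let $(M,g)$ be an Anosov Riemannian manifold with $n\ge3$, in which geometrically distinct closed geodesics have distinct lengths. Let $\nabla_1,\nabla_2$ be metric connections on real Euclidean bundles, with $\|\F_1\|_\infty<\kappa/2$. If $\nabla_1^*\nabla_1$ and $\nabla_2^*\nabla_2$ have the same spectrum, then $\nabla_1$ and $\nabla_2$ are gauge equivalent.}

\subsection{Optimality of the threshold}
One would like to drop the curvature bound from Theorem B. Ceki\'c and Lefeuvre gave counterexamples in even dimensions. They conjectured that on an Anosov Riemannian manifold of odd dimension the holonomy traces always determine the connection (\cite[Conjecture 4.1]{CL2}, \cite[Section 1.2]{CL1}). The conjecture fails on every such manifold.

\medskip

\noindent{\bf Theorem C.} {\it Let $(M,g)$ be a closed Riemannian manifold with $n\ge3$.
\begin{enumerate}
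\item There is a smooth family $\nabla^t$ of metric connections on $TM$, with $\nabla^0$ the Levi-Civita connection, such that $\nabla^t$ and $\nabla^{-t}$ have conjugate holonomies along every closed geodesic. For small $t\neq0$ they are not gauge equivalent, even after complexification.
\item If $M$ is spin, the same holds for their lifts to the spinor bundle. If $M$ is also hyperbolic, then $\kappa=1$, and the curvatures $\F^t$ of the lifts satisfy $\|\F^t\|_\infty\to1/2$ as $t\to0$.
\end{enumerate}
Consequently, in each dimension $n\geq3$ the constant $1/2$ in Theorem B and Corollary 1 cannot be increased, even if $\Phi=0$.}

\subsection{Sketch of the proof of Theorem B}
The Liv\v sic theorem of \cite{CL1} gives a unitary isomorphism $u:\pi^*E_1\to\pi^*E_2$ with $\nabla_Xu+\Phi u=0$. We must show that its vertical derivative $Z=u^{-1}d_vu$ vanishes. We prove the identity
\begin{equation}\label{key}
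\I(Z)+(n-1)\|\Phi\|^2+2\int_{SM}\sum_i\langle Z(e_i),\F_1(v,e_i)\rangle\,d\mu=\Q(u),
\end{equation}
where $\I$ is the index form and $\mu$ is the Liouville measure.

The usual Pestov identity with a connection \cite{GPSU} expresses $\I(Z)$ through the {\it difference} of the two curvatures, and so it needs both to be small. The new ingredient is that the Chern--Simons form of the two connections, multiplied by the $(n-2)$-nd power of the symplectic form, computes the same expression for their {\it sum}. Thus the unknown curvature can be eliminated, at the cost of a topological term $\Q(u)$. The mechanism resembles the Chern--Weil energy identity for instantons on K\"ahler manifolds.

For $n\ge3$ and $\Omega^{n-2}$ exact, a count of vertical directions gives $\Q(u)=0$. The remaining curvature term is bounded by means of the Brunn--Minkowski inequality in the fibres, and this gives the sharp constant.

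\section{Theorem B implies Theorem A}

We use the reduction of \cite[Section 2]{DP}. By convexity and a partition of unity, there is a 1-form $\vartheta$ such that each $\vartheta_x$ lies in the open region bounded by $\Sigma\cap T_x^*M$. The translation $(x,p)\mapsto(x,p-\vartheta_x)$ maps $\Sigma$ onto the unit cosphere bundle of a Finsler metric $F$. It is symplectic if on the target we replace $\Omega$ by $\Omega-d\vartheta$.

Hence the characteristics of $\Sigma$ project to the magnetic geodesics of $(F,\Omega-d\vartheta)$, and the magnetic flow is Anosov. The class $[\Omega]$ is unchanged, and holonomy does not depend on parametrization. As $\kappa>0$, Theorem B applies with $\nabla_1$ flat, $\beta=0$ and $\Phi=0$. For the first assertion take $\nabla_1$ trivial and of the same rank as the given connection. The converse implications are clear. \qed

\section{Proof of Theorem B}

In this section $n\ge2$ and $\Omega$ is arbitrary, unless stated otherwise.

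\subsection{Canonical framing and Jacobi equation}\label{frame}
Let $\alpha=F_{v^i}\,dx^i$ be the Hilbert form on $SM$, and let $\omega=-d\alpha+\pi^*\Omega$. The generator $X$ satisfies
\[
i_X\omega=0,\qquad \alpha(X)=1,\qquad d\pi(X)=v.
\]
The form $d\mu=\alpha\wedge\omega^{n-1}/(n-1)!$ is a flow invariant volume form, and we use it to orient $SM$.

Let $\V=\ker d\pi$. We identify $\V_{(x,v)}$ with $T_v(S_xM)\subset T_xM$, and write $\langle\cdot,\cdot\rangle$ for the fundamental tensor $\frac12[F^2]_{v^iv^j}$. For sections $\xi$ of $\V$ and vectors $U$ tangent to $SM$, the coordinate expressions give
\begin{equation}\label{twist}
\omega(U,\xi)=\langle d\pi(U),\xi\rangle,\qquad d\pi[\xi,X]=\xi .
\end{equation}

Call an operator $D$ on sections of $\V$ a {\it metric derivative} if $D(f\xi)=(Xf)\xi+fD\xi$ and $X\langle\xi,\eta\rangle=\langle D\xi,\eta\rangle+\langle\xi,D\eta\rangle$. Then
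\[
h\xi:=[\xi,X]+D\xi
\]
is tensorial in $\xi$, and $d\pi(h\xi)=\xi$, $\alpha(h\xi)=0$. The next lemma is a standard construction, cf.\ \cite{Fo}.

\begin{Lemma}\label{framing}
There is a unique metric derivative $D$ for which $\omega(h\xi,h\eta)=0$ for all $\xi,\eta$. For this $D$ there is a symmetric endomorphism $\RR$ of $\V$ such that
\begin{equation}\label{comm}
[X,\xi]=D\xi-h\xi,\qquad [X,h\xi]=h(D\xi)+\RR\xi\mod X .
\end{equation}
\end{Lemma}

\begin{proof}
Metric derivatives exist, and any two differ by a skew endomorphism $S$ of $\V$. By \eqref{twist}, replacing $D$ with $D+S$ adds $-2\langle S\xi,\eta\rangle$ to $\omega(h\xi,h\eta)$. This gives existence and uniqueness.

The first relation in \eqref{comm} is the definition of $h$. Write $[X,h\xi]=h(A\xi)+\RR\xi$ modulo $X$. Since $L_X\omega=0$,
\[
0=(L_X\omega)(h\xi,\eta)=X\langle\xi,\eta\rangle-\langle A\xi,\eta\rangle-\langle\xi,D\eta\rangle .
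\]
So $A=D$, and it follows that $\RR$ is tensorial. Finally,
$0=(L_X\omega)(h\xi,h\eta)=\langle\RR\xi,\eta\rangle-\langle\xi,\RR\eta\rangle$.
\end{proof}

By \eqref{comm}, a field $hz+w$ along an orbit is flow invariant modulo $X$ exactly when $w=\dot z$ and $\ddot z+\RR z=0$, where the dot stands for $D$. This is the Jacobi equation used in \eqref{kappa}. For a Riemannian geodesic flow, uniqueness shows that $D$ is the covariant derivative, $h$ is the horizontal lift, and $\RR\xi=R(\xi,v)v$.

Let $(e_i)$ be a local orthonormal frame of $\V$, and put $H_i=he_i$. The frame $(X,H_i,e_i)$ has a dual coframe $(\alpha,H^i,e^i)$, in which $\omega=\sum H^i\wedge e^i$. Therefore every 3-form $\zeta$ on $SM$ satisfies
\begin{equation}\label{three}
\zeta\wedge\frac{\omega^{n-2}}{(n-2)!}=\sum_{i}\zeta(X,H_i,e_i)\,d\mu .
\end{equation}

\subsection{Index form}
Let $\mathcal E\to SM$ be a Euclidean bundle with a metric connection. Together with $D$ it induces a derivative along $X$ on $\V^*\otimes\mathcal E$, which we also denote by $D$. For a section $Z$ of this bundle set
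\[
\I(Z):=\int_{SM}\{|DZ|^2-\langle Z\circ\RR,Z\rangle\}\,d\mu .
\]
From now on $\|\cdot\|$ is the norm in $L^2(\mu)$.

\begin{Lemma}\label{index}
We have $\I(Z)\ge\kappa\|Z\|^2$. If $\phi$ is Anosov, then $\kappa>0$.
\end{Lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\re)$ with $\int\chi^2=1$. Along an orbit, apply \eqref{kappa} to the components of $\chi(t/T)Z$ in a parallel orthonormal frame of $\mathcal E$. Integrate over the initial point and use the invariance of $\mu$. This gives $T(\I(Z)-\kappa\|Z\|^2)+O(1)\ge0$, and we let $T\to\infty$.

For the second claim we use two solutions of the Riccati equation, as in \cite{PSU}. The weak stable and unstable bundles of an Anosov magnetic flow meet $\V$ only in zero. This is the transversality theorem of \cite{PP,P3}, which is also the input to the Index Lemma of \cite{DP}. Modulo $X$ these bundles are Lagrangian, so they are graphs $\{h\xi+U^{\pm}\xi\}$ of continuous symmetric endomorphisms $U^\pm$ of $\V$. They are complementary, so $U^+-U^-$ is invertible.

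Invariance under the flow gives $\dot U+U^2+\RR=0$ for $U=U^\pm$. Hence
\[
|\dot z|^2-\langle\RR z,z\rangle=|\dot z-Uz|^2+\tfrac{d}{dt}\langle Uz,z\rangle .
\]
The left side of \eqref{kappa} thus equals $\int|\dot z-U^\pm z|^2\,dt$ for either sign. By the triangle inequality it is at least $\frac14\int|(U^+-U^-)z|^2\,dt$. Compactness of $SM$ gives $\kappa>0$.
\end{proof}

\subsection{Integration along the fibres}
A section $w$ of a bundle pulled back from $M$ has a vertical derivative $d_vw$, which needs no connection. We write $e_iw=d_vw(e_i)$.

\begin{Lemma}\label{div}
Let $\mathcal W\to M$ be a Euclidean bundle, $\eta$ a $\mathcal W$-valued $2$-form on $M$, and $w$ a section of $\pi^*\mathcal W$. Then
\[
\int_{SM}\sum_i\langle e_iw,\eta(v,e_i)\rangle\,d\mu=0 .
\]
\end{Lemma}

\begin{proof}
Choose a metric connection on $\mathcal W$ and let
\[
\zeta=d\langle w,\pi^*\eta\rangle=\langle\nabla w\wedge\pi^*\eta\rangle+\langle w,\pi^*d^\nabla\eta\rangle .
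\]
Then $\zeta(X,H_i,e_i)=\langle e_iw,\eta(v,e_i)\rangle$. Now apply \eqref{three} and Stokes' theorem.
\end{proof}

In local coordinates $d\mu$ is a constant multiple of $dx\,d\mu_x$. Here $\mu_x$ is the measure on $S_xM$ which corresponds, under the Legendre transform, to the cone measure of the dual unit ball. The next inequality is Hilbert's infinitesimal form of the Brunn--Minkowski inequality, see \cite{KM}. We recall the proof in order to fix the normalization.

\begin{Lemma}\label{poinc}
If $w\in C^\infty(S_xM)$ and $\int w\,d\mu_x=0$, then
\[
(n-1)\int w^2\,d\mu_x\le\int|d_vw|^2\,d\mu_x .
\]
\end{Lemma}

\begin{proof}
Identify $T_xM$ with $\re^n$, and $S_xM$ radially with the round sphere $S^{n-1}$. Subscripts denote covariant derivatives on $S^{n-1}$ in an orthonormal frame. Let $m_{ij}=F_{ij}+F\delta_{ij}$. The metric of $S_xM$ becomes $m/F$, and $d\mu_x=F\det m\,d\sigma$, where $\sigma$ is the round measure. The cofactor matrix $c^{ij}$ of $m$ is divergence free, because $m$ is a Codazzi tensor.

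For small $t$, the function $F_t=F(1+tw)$ is the support function of a smooth convex body. Let $V(t)$ be its volume, and let $m_t$ be the matrix $m$ formed with $F_t$. Then $V'(t)=\int wF\det m_t\,d\sigma$, so $V'(0)=0$. The Brunn--Minkowski inequality says that $V^{1/n}$ is concave. Therefore
\begin{align*}
0\ge V''(0)&=\int wF\,c^{ij}\,(w\,m_{ij}+Fw_{ij}+2F_jw_i)\,d\sigma\\
&=\int\{(n-1)w^2F\det m+w\,c^{ij}(F^2w_i)_j\}\,d\sigma\\
&=\int\{(n-1)w^2-|d_vw|^2\}\,d\mu_x.\qedhere
\end{align*}
\end{proof}

\subsection{Chern--Simons forms}
Let $\nabla$ and $\nabla'=\nabla+B$ be connections on the same bundle, with curvatures $\F$ and $\F'=\F+d^\nabla B+B\wedge B$. Their Chern--Simons form \cite{CS} is
\begin{equation}\label{cs}
\cs(\nabla,\nabla')=\tr\big(B\wedge(\F+\F')\big)-\tfrac13\tr(B\wedge B\wedge B).
\end{equation}
It satisfies $d\cs(\nabla,\nabla')=\tr(\F'\wedge\F')-\tr(\F\wedge\F)$. If $\nabla''=\nabla'+C$, then expanding the definition gives
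\begin{equation}\label{triangle}
\cs(\nabla,\nabla'')=\cs(\nabla,\nabla')+\cs(\nabla',\nabla'')-d\tr(B\wedge C).
\end{equation}

Let $(E_j,\nabla_j)$, $j=1,2$, be Hermitian bundles over $M$ with unitary connections and curvatures $\F_j$. Let $u:\pi^*E_1\to\pi^*E_2$ be a unitary isomorphism. On $\pi^*E_1$ consider the connections
\[
\nabla^1=\pi^*\nabla_1,\qquad\nabla^2=u^{-1}\circ\pi^*\nabla_2\circ u ,
\]
and define the {\it charge} of $u$ by
\[
\Q(u):=-\int_{SM}\cs(\nabla^1,\nabla^2)\wedge\frac{\omega^{n-2}}{(n-2)!}.
\]
Note that $d\cs(\nabla^1,\nabla^2)$ is the pull-back of the 4-form $\tr(\F_2\wedge\F_2)-\tr(\F_1\wedge\F_1)$ on $M$.

We put $Z:=u^{-1}d_vu$. If $n\geq3$, the fibres of $\pi$ are simply connected, and the closed fibrewise 1-form $\tr Z$ has a unique primitive with zero mean on each fibre. Thus
\begin{equation}\label{logdet}
\tr Z=i\,d_vw\quad\text{for some }w\in C^\infty(SM,\re)\qquad(n\ge3).
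\end{equation}

\begin{Lemma}\label{charge}
The charge does not depend on $\nabla_1,\nabla_2$, and it is unchanged under homotopies of $u$. It vanishes in each of the following cases:
\begin{enumerate}
\item $u$ is homotopic to the pull-back of an isomorphism $E_1\to E_2$;
\item $n\ge3$ and $\Omega^{n-2}$ is exact;
\item $n\ge3$ and the bundles have rank one.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{three}, $\pi^*\zeta\wedge\omega^{n-2}=0$ for every 3-form $\zeta$ on $M$. With \eqref{triangle}, this shows that $\Q$ does not depend on the connections. It also shows that $\Q(u)=0$ when $u$ is a pull-back.

A homotopy of $u$ defines a Chern--Simons form on $SM\times[0,1]$. The differential of its product with $\omega^{n-2}$ is the pull-back of a $2n$-form on $SM$, and is therefore zero. Stokes' theorem gives homotopy invariance, and (1) follows.

For (2), write $\Omega^{n-2}=d\rho$. Since $\omega-\pi^*\Omega=-d\alpha$, we have $\omega^{n-2}=d\eta$ with
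\[
\eta=\pi^*\rho-\alpha\wedge\sum_{k=0}^{n-3}\omega^k\wedge\pi^*\Omega^{n-3-k}.
\]
Hence
\[
\int_{SM}\cs(\nabla^1,\nabla^2)\wedge\omega^{n-2}=\int_{SM}d\cs(\nabla^1,\nabla^2)\wedge\eta .
\]
The form $\omega$ vanishes on pairs of vertical vectors. The form $\alpha$ and all pull-backs vanish when one vertical vector is inserted. So the last integrand vanishes as soon as $n-2$ of its arguments are vertical. It has top degree and $\V$ has rank $n-1$, so it is zero.

In case (3) the cubic term in \eqref{cs} is absent, and both curvatures are pull-backs. Therefore
$\cs(\nabla^1,\nabla^2)(X,H_i,e_i)=Z(e_i)\,(\F_1+\F_2)(v,e_i)$.
Now use \eqref{three}, \eqref{logdet} and Lemma \ref{div}.
\end{proof}

\subsection{The Pestov identity}
On homomorphisms we use the inner product $\langle A,A'\rangle=\operatorname{Re}\tr(A^*A')$, which equals $-\tr(AA')$ on skew-Hermitian endomorphisms. Let $\Phi$ be a Higgs field on $E_2$, and suppose that
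\begin{equation}\label{transport}
\nabla_Xu+\Phi u=0,\qquad\text{where }\ \nabla u:=\pi^*\nabla_2\circ u-u\circ\pi^*\nabla_1 .
\end{equation}
Both $Z$ and $f_1:=\F_1(v,\cdot)|_{\V}$ are sections of $\V^*\otimes\mathcal E$, where $\mathcal E$ is the bundle of skew-Hermitian endomorphisms of $\pi^*E_1$. We give $\mathcal E$ the connection induced by $\nabla^1$. The following is identity \eqref{key}.

\begin{Theorem}\label{pestov}
Every unitary solution of \eqref{transport} satisfies
\[
\I(Z)+(n-1)\|\Phi\|^2+2\int_{SM}\langle Z,f_1\rangle\,d\mu=\Q(u).
\]
\end{Theorem}

\begin{proof}
Put $\Psi=u^{-1}\Phi u$ and $\nabla^3=\nabla^2+\Psi\alpha$, and let
\[
B=\nabla^3-\nabla^1=u^{-1}\nabla u+\Psi\alpha .
\]
Equation \eqref{transport} says that $B(X)=0$. Also $B|_\V=Z$. The curvatures of $\nabla^1$, $\nabla^2$ and $\nabla^3$ are
\[
\F^1=\pi^*\F_1,\qquad \F^2=u^{-1}(\pi^*\F_2)u,\qquad
\F^3=\F^2+u^{-1}\pi^*(\nabla_2\Phi)u\wedge\alpha+\Psi\,d\alpha .
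\]
By \eqref{twist}, $d\alpha(X,\xi)=0$ for $\xi\in\V$. Hence
\begin{equation}\label{semibasic}
\F^1(X,\xi)=\F^3(X,\xi)=0\qquad(\xi\in\V).
\end{equation}
Define $f_3(\xi)=\F^3(X,h\xi)$, and note that $f_1(\xi)=\F^1(X,h\xi)$.

{\it The difference of the curvatures.} Since $B(X)=0$, we have $i_X(\F^3-\F^1)=i_Xd^{\nabla^1}B$. Let $W=B\circ h$. By \eqref{comm},
\[
d^{\nabla^1}B(X,\xi)=(DZ+W)(\xi),\qquad d^{\nabla^1}B(X,h\xi)=(DW-Z\circ\RR)(\xi).
\]
Together with \eqref{semibasic}, this gives
\begin{equation}\label{jacobi}
W=-DZ,\qquad -D^2Z-Z\circ\RR=f_3-f_1 .
\end{equation}
Pair the second equation with $Z$ and integrate by parts along the flow:
\begin{equation}\label{diff}
\I(Z)=\int_{SM}\langle Z,f_3-f_1\rangle\,d\mu .
\end{equation}

{\it The sum of the curvatures.} Evaluate $\cs(\nabla^1,\nabla^3)$ on $(X,H_i,e_i)$. The cubic term vanishes because $B(X)=0$. With $G=\F^1+\F^3$, the other term is
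\[
\tr\big(B(X)G(H_i,e_i)-B(H_i)G(X,e_i)+B(e_i)G(X,H_i)\big).
\]
By \eqref{semibasic} only the last summand survives. So \eqref{three} gives
\begin{equation}\label{sum1}
\int_{SM}\cs(\nabla^1,\nabla^3)\wedge\frac{\omega^{n-2}}{(n-2)!}=-\int_{SM}\langle Z,f_1+f_3\rangle\,d\mu .
\end{equation}
On the other hand,
\[
\cs(\nabla^2,\nabla^3)=2\alpha\wedge\tr(\Psi\F^2)-|\Phi|^2\,\alpha\wedge d\alpha .
\]
This form takes the value $|\Phi|^2$ on each $(X,H_i,e_i)$, since $\F^2(H_i,e_i)=0$ and $d\alpha(H_i,e_i)=-1$. By \eqref{triangle} and Stokes' theorem, the left side of \eqref{sum1} equals $-\Q(u)+(n-1)\|\Phi\|^2$. Thus
\begin{equation}\label{sum}
\int_{SM}\langle Z,f_3+f_1\rangle\,d\mu=\Q(u)-(n-1)\|\Phi\|^2 .
\end{equation}
Subtracting \eqref{sum} from \eqref{diff} eliminates $f_3$ and proves the theorem.
\end{proof}

\subsection{End of the proof of Theorem B}
Let $\beta$ be a real 2-form on $M$, with $\beta=0$ if $n=2$. Put $\varepsilon=\|\F_1-i\beta\Id\|_\infty$. Let $a(x):E_{1,x}\to E_{2,x}$ be the average of $u(x,\cdot)$ with respect to $\mu_x$.

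\begin{Lemma}\label{curv}
We have
\[
\Big|\int_{SM}\langle Z,f_1\rangle\,d\mu\Big|\le\varepsilon\sqrt{n-1}\,\|Z\|\,\|u-a\|\le\varepsilon\|Z\|^2 .
\]
\end{Lemma}

\begin{proof}
Let $G=\F_1-i\beta\Id$ and $G_i=G(v,e_i)$. By \eqref{logdet} and Lemma \ref{div}, the term $i\beta\Id$ contributes nothing to the integral. As $u$ is unitary,
\[
\int_{SM}\langle Z,f_1\rangle\,d\mu=\int_{SM}\sum_i\langle e_iu,\,uG_i\rangle\,d\mu
=\int_{SM}\sum_i\langle e_iu,\,(u-a)G_i\rangle\,d\mu .
\]
The second equality is Lemma \ref{div} with $w=u$ and $\eta=aG$.

Since $G_iG_i^*=G_i^*G_i$, we have
\[
\sum_i|(u-a)G_i|^2\le(n-1)\varepsilon^2|u-a|^2 .
\]
Also $|d_vu|=|Z|$. The first inequality now follows from Cauchy--Schwarz. The second follows from Lemma \ref{poinc}, applied to the components of $u-a$.
\end{proof}

\begin{Theorem}\label{general}
Let $n\ge2$ and let $\Omega$ be any closed $2$-form. Every unitary solution of \eqref{transport} satisfies
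\[
(\kappa-2\varepsilon)\|Z\|^2+(n-1)\|\Phi\|^2\le\Q(u).
\]
In particular, if $\varepsilon<\kappa/2$, then $\Q(u)\ge0$. In that case $\Q(u)=0$ if and only if $\Phi=0$ and $u$ is the pull-back of a parallel isomorphism $E_1\to E_2$.
\end{Theorem}

\begin{proof}
The inequality follows from Theorem \ref{pestov} and Lemmas \ref{index} and \ref{curv}. If $\varepsilon<\kappa/2$ and $\Q(u)=0$, then $Z=0$ and $\Phi=0$. The fibres are connected, so $u=\pi^*a$. Equation \eqref{transport} now reads $\nabla_va=0$ for all $v\in SM$, so $a$ is parallel. The converse is Lemma \ref{charge}(1).
\end{proof}

To produce $u$ we use the following Liv\v sic theorem of Ceki\'c and Lefeuvre \cite[Theorem 1.3]{CL1}. {\it Consider a transitive Anosov flow on a closed manifold, and two Hermitian bundles with unitary connections over that manifold. If their holonomies have the same trace along every primitive periodic orbit, then there is a smooth unitary isomorphism between the bundles which intertwines the parallel transports along the flow.}

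Assume the hypotheses of Theorem B. The flow $\phi$ is Anosov and preserves a volume on a connected manifold, so it is transitive. Apply the Liv\v sic theorem to $\pi^*\nabla_1$ and $\pi^*\nabla_2+\Phi\alpha$. Differentiating the intertwining relation in time gives a unitary solution $u$ of \eqref{transport}. By Lemma \ref{charge}(2), $\Q(u)=0$. Theorem \ref{general} completes the proof. \qed

\begin{Remark}{\rm
Theorem \ref{general} contains \cite[Theorem B]{DP}, and hence \cite[Theorem A]{DP}, for all $n\ge2$ and all $\Omega$. Suppose that $\phi$ is Anosov and $Xw=b(x)+\theta_x(v)$, where $b$ is a function and $\theta$ is a 1-form on $M$. On the trivial line bundle take $\nabla_1=d$, $\nabla_2=d+i\theta$, $\Phi=ib$ and $u=e^{-iw}$. Then $u$ solves \eqref{transport} and is null-homotopic, so $\Q(u)=0$. Hence $b=0$, $w$ is a function on $M$, and $\theta=dw$.

By Lemma \ref{charge}(3), Theorem B also holds for line bundles with no condition on $\Omega$.}
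\end{Remark}

\section{Proof of the corollaries}

\subsection{Corollary 1}
Since $\RR\le-\Id$, we have $\kappa\ge1$, and the first assertion is a case of Theorem B. Suppose that $\|\F_1\|_\infty=1/2$, and let $u$ be given by the Liv\v sic theorem. If $Z\equiv0$, then Theorem \ref{pestov} gives $\Phi=0$, and we finish as before. Otherwise Theorem \ref{pestov} and Lemma \ref{curv} give
\[
\|DZ\|^2+\|Z\|^2\le\I(Z)\le\sqrt{n-1}\,\|Z\|\,\|u-a\|\le\|Z\|^2,
\]
so equality holds throughout.

Thus $DZ=0$, and by transitivity $|Z|$ is a non-zero constant. Also $\langle Z\circ\RR,Z\rangle=-|Z|^2$ everywhere. Equality in the Poincar\'e inequality on the round sphere means that $u=a+c(v)$, with $c$ linear in $v$.

The even part of $u^*u=\Id$ is $a^*a+c(v)^*c(v)=\Id$. So $|c(v)|^2=k(x)$ does not depend on the unit vector $v$. By polarization $\langle Z(\xi),Z(\eta)\rangle=k\langle\xi,\eta\rangle$, and $k>0$. The relation $\langle Z\circ\RR,Z\rangle=-|Z|^2$ becomes $\operatorname{Ric}(v,v)=-(n-1)$. As $K\le-1$, this forces $K\equiv-1$. \qed

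\subsection{Corollary 2}
By the Duistermaat--Guillemin trace formula, the leading singularity of the wave trace at the length of a primitive closed geodesic is a multiple of the trace of the holonomy. The factor is non-zero and depends only on $g$; see \cite[Section 1.3]{CL1}. For real bundles the two orientations of the geodesic give the same trace. Hence Theorem B applies to the complexifications and gives a parallel isomorphism $a$.

For generic $s\in\re$ the real parallel map $\operatorname{Re}a+s\operatorname{Im}a$ is invertible. The orthogonal factor in its polar decomposition is a gauge equivalence. \qed

\section{Proof of Theorem C}

Let $\nabla$ be the Levi-Civita connection and $R$ its curvature. For $y,z\in T_xM$, let $y\wedge z$ be the skew map $w\mapsto\langle y,w\rangle z-\langle z,w\rangle y$. Given a vector field $b$, define metric connections
\[
\nabla^t_y=\nabla_y+t\,b\wedge y .
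\]

For $(x,v)\in SM$, let $r(v)$ be the reflection in $v^\perp$. (It appears in \cite{CL2} as an example of a polynomial map from a sphere to an orthogonal group.) Along a geodesic $\gamma$, the field $r(\dot\gamma)$ is $\nabla$-parallel. Moreover,
\[
r(v)\,(b\wedge v)\,r(v)^{-1}=r(v)b\wedge r(v)v=-b\wedge v .
\]
Therefore $\nabla^{-t}_{\dot\gamma}\circ r(\dot\gamma)=r(\dot\gamma)\circ\nabla^t_{\dot\gamma}$. If $\gamma$ is closed, then $r(\dot\gamma(0))$ conjugates the two holonomies. This holds for every $b$ and every $t$.

The curvature of $\nabla^t$ is $R+tL+t^2P$, where
\[
L(y,z)=\nabla_yb\wedge z-\nabla_zb\wedge y,\qquad P(y,z)=[b\wedge y,\,b\wedge z].
\]
Fix $x_0\in M$, and choose $b$ with $|b(x_0)|=1$ and $\nabla b(x_0)=\Id$. At $x_0$ we then have
\[
L(y,z)=2\,y\wedge z,\qquad P(y,z)=y^\perp\wedge z^\perp ,
\]
where $\perp$ denotes the projection onto $b^\perp$. Normalize the Hilbert--Schmidt inner product so that the $e_i\wedge e_j$ with $i<j$ are orthonormal. Then $\langle L,P\rangle=(n-1)(n-2)$ at $x_0$. So the squared norms of the curvatures of $\nabla^t$ and $\nabla^{-t}$ at $x_0$ differ by
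\begin{equation}\label{normdiff}
4t\langle R,L\rangle+4(n-1)(n-2)\,t^3 .
\end{equation}
Since $n\ge3$, this is non-zero for all small $t\ne0$. The pointwise norm of the curvature is invariant under unitary gauge equivalence, and (1) follows.

Now let $M$ be spin. Let $c$ be Clifford multiplication on the complex spinor bundle, with $c(y)^*=-c(y)$ and $c(y)^2=-|y|^2$. The Lie algebra $\mathfrak{so}(T_xM)$ acts by $\sigma(y\wedge z)=\frac14[c(y),c(z)]$, and the lift of $\nabla^t$ is $\nabla_y+t\,\sigma(b\wedge y)$.

For a unit vector $v$, the map $c(v)$ is unitary, and it is parallel along geodesics. It anticommutes with
\[
\sigma(b\wedge v)=\tfrac12\,c\big(b-\langle b,v\rangle v\big)\,c(v).
\]
So $c(\dot\gamma)$ conjugates the holonomies of the two lifts, as $r(\dot\gamma)$ did above.

The elements $\frac12c(e_i)c(e_j)$ with $i<j$ are mutually orthogonal and have equal norms. Hence $\sigma$ multiplies Hilbert--Schmidt norms by a constant. The curvature of the lift is $\F^t=\sigma(R+tL+t^2P)$, so \eqref{normdiff} shows that the lifts are inequivalent for small $t\ne0$.

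Finally, let $M$ be hyperbolic. Then $\RR=-\Id$, so $\kappa=1$. Also $R(y,z)=y\wedge z$, so $\F^0(v,e_i)=\frac12c(v)c(e_i)$ is one half of a unitary map. Hence $\|\F^0\|_\infty=1/2$, and $\|\F^t\|_\infty\to1/2$ as $t\to0$.

Closed hyperbolic manifolds exist in every dimension \cite{Bo}. Each has a finite cover which is stably parallelizable, and in particular spin \cite{Su}. This proves the last assertion. \qed

\end{document}
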